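\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\widehat{\operatorname{CH}}{}}
\newcommand{\dg}{\widehat{\deg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\db}{\bar\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmetic standard conjectures]{The arithmetic standard conjectures for Grassmannians and flag varieties of type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Arakelov Chow group of a fiber bundle with small fibers is a deformed tensor product. Together with a concavity theorem and some Schubert calculus, this proves the hard Lefschetz and Hodge index conjectures of Gillet and Soul\'e, in every codimension, for all Grassmannians, all flag varieties of $SL_N$ and all cominuscule varieties with their standard metrics. We also prove them for smooth projective toric varieties with invariant metrics.
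\end{abstract}
\maketitle

\section{Introduction}
Our subject is the arithmetic Chow ring $\CH(X)=\bigoplus_{p=0}^{n+1}\CH^p(X)$, with real coefficients, of a smooth projective scheme $X$ of relative dimension $n$ over $\Z$. Call $\ell\in\CH^1(X)$ a \emph{Lefschetz class} if the following hold whenever $2p\le n+1$.
\begin{itemize}
\item[(HL)] The map $\ell^{n+1-2p}\colon\CH^p(X)\to\CH^{n+1-p}(X)$ is bijective.
\item[(HI)] If $0\ne x\in\CH^p(X)$ and $\ell^{n+2-2p}x=0$, then $(-1)^p\,\dg(x^2\ell^{n+1-2p})>0$.
\end{itemize}
A hermitian line bundle is \emph{arithmetically ample} if it is ample, has positive curvature, and the sections of each large power are spanned by those of sup norm less than $1$. The \emph{arithmetic standard conjectures} of Gillet and Soul\'e \cite{GS2}, in the form given in \cite{Mo,So}, predict that the first Chern class of such a bundle is a Lefschetz class.

Let $G$ be a simply connected simple Chevalley group over $\Z$, with standard compact form $K\subset G(\C)$. A dominant weight $\lambda\neq0$ determines a flag variety $X_\lambda=G/P_\lambda$ and an ample line bundle $L_\lambda$ on it. The \emph{standard metric} on $L_\lambda$ is the $K$-invariant metric giving norm $1$ to an integral generator at the base point. A fundamental weight is \emph{cominuscule} if its simple root has coefficient $1$ in the highest root. Our main result is this:

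\begin{theorem}\label{thm:main}
Let $\lambda\ne0$ be a sum of cominuscule fundamental weights; for $G=SL_N$ this allows every nonzero dominant weight. Give $L_\lambda$ the standard metric, or any smooth metric of positive curvature that is pointwise at most the standard one. Then $\hat c_1(\bar L_\lambda)$ is a Lefschetz class on $X_\lambda$.
\end{theorem}

Every arithmetically ample $K$-invariant metric is covered, since it is the standard metric times a constant less than $1$. The varieties include all Grassmannians and flag varieties of type A, quadrics, Lagrangian Grassmannians, spinor varieties, the Cayley plane and the Freudenthal variety.

The conjectures were proved for arithmetic surfaces by Faltings \cite{Fa} and Hriljac \cite{Hr}, and for $p=1$ by Moriwaki \cite{Mo}. Much less is known in higher codimension. K\"unnemann \cite{Ku} reduced the problem to the Arakelov Chow group and settled projective space. K\"unnemann and Maillot \cite{KM} treated cellular schemes after multiplying the metric by a sufficiently small constant. The closest work is that of Kresch and Tamvakis \cite{KT}, who proved the conjectures for the Grassmannian of lines $G(2,N)$ with its standard metric, using estimates for Racah polynomials. To our knowledge the Grassmannians $G(k,N)$ with $2<k<N-2$ have remained open, as have flag varieties of type A in general.

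The starting point is an idea of McDaniel \cite{McD}. To prove the strong Lefschetz property for coinvariant rings, he rescales a Leray--Hirsch basis so that a free extension of Lefschetz algebras degenerates to their tensor product. We use this degeneration twice. First, when $X$ is cellular, its Arakelov Chow group is a deformation of $H^*(X)\otimes\R[\epsilon]/(\epsilon^2)$. Hence for each class $\ell$ of positive curvature there is a least real number $\mu(X,\ell)$ such that $\ell-a(\mu(X,\ell))$ is not a Lefschetz class. Here subtracting $a(c)$ multiplies the metric by $e^{c/2}$. We call $\mu(X,\ell)$ the \emph{margin} of $\ell$; the goal is to show that it is positive. Second, the margin is inherited along fiber bundles:

\begin{theorem}\label{thm:fib}
Let $\pi\colon Y\to X$ be a smooth morphism of smooth projective cellular schemes over $\Z$. Suppose that a complex fiber $F$ is connected and that $H^*(Y(\C),\R)\to H^*(F,\R)$ is onto. If $\ell\in\CH^1(X)$ and $M\in\CH^1(Y)$ have positive curvature, then
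\[\liminf_{t\to0^+}\mu(Y,\pi^*\ell+tM)\ge\mu(X,\ell).\]
\end{theorem}

Theorem \ref{thm:fib} only concerns classes near the boundary of the ample cone. We reach the interior by proving that the margin is concave on invariant classes. This reduces Theorem \ref{thm:main} to cominuscule varieties, where the deformation term turns out to be a nonnegative diagonal operator in Kostant's basis of harmonic forms. The margin also gives a short proof in a second family of cases.

\begin{theorem}\label{thm:toric}
Let $X$ be a smooth projective toric scheme over $\Z$, and let $\bar L$ be arithmetically ample, with a smooth metric invariant under the compact torus. Then $\hat c_1(\bar L)$ is a Lefschetz class.
\end{theorem}

Section 2 contains the linear algebra. Section 3 applies it to arithmetic Chow rings and proves Theorem \ref{thm:fib}. In Section 4 we study the margin of cominuscule varieties, flag varieties and toric varieties, and prove Theorem \ref{thm:toric}. Theorem \ref{thm:main} is assembled in Section 5, and Section 6 describes what is left open.

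\section{Lefschetz Modules and their Extensions}

\begin{definition}
A \emph{Lefschetz module} of degree $d$ is a finite-dimensional real vector space $V=\bigoplus_{p=0}^dV^p$ with a symmetric form $Q$, vanishing on $V^p\times V^q$ unless $p+q=d$, and a self-adjoint operator $L$ of degree one. For $2p\le d$ we require that $L^{d-2p}\colon V^p\to V^{d-p}$ be bijective, and that
\[\langle v,w\rangle=(-1)^pQ(v,L^{d-2p}w)\]
be positive definite on the primitive subspace $P^p=V^p\cap\ker L^{d-2p+1}$.
\end{definition}

For $2p\le d$ the decomposition $V^p=\bigoplus_{j\le p}L^{p-j}P^j$ is orthogonal for the form $B_p(v,w)=Q(v,L^{d-2p}w)$. We put $P^p=0$ for $2p>d$.

\begin{lemma}\label{lem:std}
\begin{enumerate}
\item Being a Lefschetz module is an open condition on $(Q,L)$.
\item Let $L_s$ be a continuous path of self-adjoint operators of degree one for which all the maps $L_s^{d-2p}$ are bijective. If one $(V,Q,L_s)$ is a Lefschetz module, then all are.
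\item A tensor product of Lefschetz modules is a Lefschetz module for the operator $L\otimes1+1\otimes L'$.
\end{enumerate}
\end{lemma}
\begin{proof}
While the maps $L^{d-2p}$ are bijective and $Q$ is nondegenerate, the primitive subspaces vary continuously and carry nondegenerate forms. This gives (1) and (2). Every Lefschetz module is an orthogonal sum of copies of $H^*(\PP^k)$, shifted by some $p$ and with the form multiplied by $(-1)^p$. So (3) follows from the Hodge--Riemann relations on $\PP^k\times\PP^l$.
\end{proof}

Let $(H,Q,L)$ be a nonzero Lefschetz module of degree $n$. An \emph{extension} of $H$ is a graded space $V$ with exact sequences
\[0\to H^{p-1}\xrightarrow{\ a\ }V^p\xrightarrow{\ \zeta\ }H^p\to0,\]
a symmetric form $\hat Q$ pairing $V^p$ with $V^{n+1-p}$, and a self-adjoint operator $\ell$ of degree one, such that
\[\ell a=aL,\qquad\zeta\ell=L\zeta,\qquad\hat Q(ay,x)=Q(y,\zeta x).\]
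Put $\epsilon=a\zeta$. A graded section $\sigma$ of $\zeta$ determines an operator $\kappa$ of degree zero on $H$ by
\begin{equation}\label{eq:kappa}
\ell\sigma-\sigma L=a\kappa.
\end{equation}
For $2p\le n$ write $m=n-2p$. Iterating \eqref{eq:kappa} gives
\[\ell^{m+1}\sigma=\sigma L^{m+1}+a\sum_{j=0}^mL^{m-j}\kappa L^j.\]
Thus on $P^p\subset H^p$ we have a symmetric form
\begin{equation}\label{eq:h}
h(z,z')=(-1)^p\hat Q(\sigma z',\ell^{m+1}\sigma z)=(-1)^p\sum_{j=0}^mQ(L^{m-j}z',\kappa L^jz).
\end{equation}
It does not depend on $\sigma$, because $L^{m+1}$ kills $P^p$. The \emph{margin} of the extension is
\[\mu=\min_{2p\le n}\ \min_{0\ne z\in P^p}\frac{h(z,z)}{(n-2p+1)\langle z,z\rangle}.\]
By \eqref{eq:h}, it is a continuous function of $(Q,L,\kappa)$. Replacing $\ell$ by $\ell+c\epsilon$ adds $c$ to $\kappa$, and hence to $\mu$.

\begin{proposition}\label{prop:margin}
If $\mu>0$, then $(V,\hat Q,\ell)$ is a Lefschetz module of degree $n+1$. If $\mu=0$, then for some $2p\le n$ there is an $x\in V^p$ with $\zeta x\ne0$ and $\ell^{n+1-2p}x=0$.
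\end{proposition}
\begin{proof}
Suppose that $\mu>0$, and let $x\in V^p$ satisfy $\ell^{m+1}x=0$, where $m=n-2p\ge0$. Then $z=\zeta x$ is primitive and $h(z,z)=0$, so $z=0$. Hence $x=ay$ with $y\in H^{p-1}$ and $L^{m+1}y=0$, which forces $y=0$. Since $\dim V^p=\dim V^{n+1-p}$, the map $\ell^{m+1}$ is bijective. The same holds for $\ell+c\epsilon$ for every $c\ge0$.

For $c>0$ identify $H\otimes\R[\epsilon]/(\epsilon^2)$ with $V$ by
\[z+\epsilon y\longmapsto c^{-1/2}\sigma z+c^{1/2}ay.\]
Then $\ell+c\epsilon$ becomes $L+\epsilon(1+\kappa/c)$, and $\hat Q$ becomes the tensor product form up to $O(1/c)$. By parts (1) and (3) of Lemma \ref{lem:std}, we have a Lefschetz module for large $c$. By part (2), we have one for $c=0$.

If $\mu=0$, some $z\ne0$ lies in the kernel of $h$ on some $P^p$. Then $\ell^{m+1}\sigma z=ay'$ with $y'\in H^{n-p}$ orthogonal to $P^p$. So $y'=L^{m+1}y$ for some $y\in H^{p-1}$, and we take $x=\sigma z-ay$.
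\end{proof}

Thus $\mu$ is the least $c$ for which $\ell-c\epsilon$ fails to give a Lefschetz module. Lemma \ref{lem:std}(3) now yields:

\begin{corollary}\label{cor:tensor}
If $H'$ is a nonzero Lefschetz module, then the extension $V\otimes H'$ of $H\otimes H'$ has margin at least $\mu$. Its operator \eqref{eq:kappa} is $\kappa\otimes1$.
\end{corollary}

The next lemma is an elementary form of Griffiths' computation of the curvature of Hodge bundles \cite{Gr}.

\begin{lemma}\label{lem:concave}
Let $L$ and $N$ be commuting self-adjoint operators of degree one on $(V,Q)$. Suppose that $L_s=L+sN$ makes $V$ a Lefschetz module of degree $d$ for all $s$ in an interval. Then
\[\Delta(L_s)=\prod_{2p<d}|\det B_p|,\]
computed for $L_s$ in fixed bases, is log-concave on that interval.
\end{lemma}
\begin{proof}
We compute the second derivative at one point, which we may take to be $s=0$. Put $m_p=d-2p$. For $u\in P^j$ we have $L^{m_j+1}Nu=0$, so
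\[Nu=A_ju+LS_ju+L^2C_ju\]
with $A_ju\in P^{j+1}$, $S_ju\in P^j$ and $C_ju\in P^{j-1}$. Let $a_j=\tr A_j^*A_j\ge0$, the adjoint being taken for $\langle\,,\rangle$. Note that $a_j=0$ if $m_j\le1$.

Fix $p$ with $m=m_p\ge1$, and define $T\colon V^p\to V^p$ by $L^mT=NL^{m-1}$. It is self-adjoint for $B_p$. In the decomposition $V^p\cong\bigoplus_{j\le p}P^j$ it is block tridiagonal, with blocks $A_j,S_j,C_j$, and $B_p$ equals $(-1)^j\langle\,,\rangle$ on $P^j$. Therefore $S_j^*=S_j$ and $C_{j+1}=-A_j^*$, which gives
\[\tr T^2=\sum_{j\le p}\tr S_j^2-2\sum_{j<p}a_j\ \ge\ -2\sum_{j<p}a_j.\]
If $m\ge2$, then $Nv=LTv+A_pv_0$, where $v_0$ is the primitive component of $v\in V^p$. The derivatives of $B_p$ are thus
\begin{align*}
B_p'(v,w)&=mB_p(v,Tw),\\
B_p''(v,w)&=m(m-1)\big(B_p(Tv,Tw)+(-1)^{p+1}\langle A_pv_0,A_pw_0\rangle\big),
\end{align*}
and these formulas also hold for $m=1$. It follows that
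\begin{align*}
(\log|\det B_p|)''&=m(m-1)(\tr T^2-a_p)-m^2\tr T^2\\
&\le2m_p\sum_{j<p}a_j-m_p(m_p-1)a_p.
\end{align*}
Sum over all $p$ with $2p<d$. The positive numbers among $m_j-2,m_j-4,\dots$ add up to at most $(m_j-1)^2/4$. So the coefficient of $a_j$ is at most $(m_j-1)^2/2-m_j(m_j-1)\le0$.
\end{proof}

\section{Arithmetic Chow Rings and the Proof of Theorem \ref{thm:fib}}
From now on $X$ is smooth and projective over $\Z$, with connected fibers of dimension $n$. We also assume that it is \emph{cellular}: it has a filtration by closed subschemes whose successive differences are affine spaces over $\Z$. Flag varieties and smooth projective toric schemes are cellular. Integrals are taken over complex points, and all metrics are invariant under complex conjugation $F_\infty$.

\subsection{Arithmetic Chow rings}
We recall what we need from \cite{GS1,GS2,BGS}. Let $A^p$ be the space of real $(p,p)$-forms $\eta$ with $F_\infty^*\eta=(-1)^p\eta$, and let $\tilde A^p$ be its quotient by $\im\partial+\im\db$. The closures of the cells span the Chow group of $X$ and give a basis of its cohomology (cf.\ \cite[Examples 1.9.1 and 19.1.11]{Fu}). Hence the real Chow group in codimension $p$ is $H^p:=H^{2p}(X(\C),\R)$. There is an exact sequence
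\begin{equation}\label{eq:exact}
0\to\tilde A^{p-1}\xrightarrow{\ a\ }\CH^p(X)\xrightarrow{\ \zeta\ }H^p\to0.
\end{equation}
There is also a ring homomorphism sending $x\in\CH^p(X)$ to a closed form $\omega(x)\in A^p$ representing $\zeta x$. With $dd^c=\frac{i}{2\pi}\partial\db$, one has
\[\omega(a(\eta))=dd^c\eta,\qquad a(\eta)x=a(\eta\wedge\omega(x)),\qquad\dg\,a(\eta)=\tfrac12\int_X\eta.\]
These formulas explain why $a$ is injective in \eqref{eq:exact}. If $a(\eta)=0$, then $dd^c\eta=0$, so $\eta$ may be taken harmonic; and it pairs to zero with every $\omega(x)$, hence with all of the cohomology. Multiplying a metric by $e^{-f/2}$ adds $a(f)$ to its class $\hat c_1$.

Let $Z\subset X$ be an integral closed subscheme, flat of relative dimension $k$. It defines a linear functional $\dg(\,\cdot\,|Z)$ on $\CH^{k+1}(X)$, with $\dg(a(\eta)|Z)=\frac12\int_Z\eta$. If $Z$ is smooth, this is the degree of the restriction to $Z$. Let $s$ be a section of $\bar L$ whose divisor on $Z$ is $\sum b_iZ_i$, with each $Z_i$ flat, and put $g=-\log\|s\|^2$. By \cite[Proposition 2.3.1]{BGS},
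\begin{equation}\label{eq:ind}
\dg\big(x\,\hat c_1(\bar L)\,|Z\big)=\sum b_i\,\dg(x|Z_i)+\tfrac12\int_Zg\,\omega(x),\qquad x\in\CH^k(X).
\end{equation}

\subsection{The Arakelov Chow group}
Call $\ell\in\CH^1(X)$ \emph{positive} if $\omega=\omega(\ell)$ is a K\"ahler form. Then $H=\bigoplus H^p$ is a Lefschetz module for $Q(y,z)=\frac12\int_X yz$ and $L=\zeta\ell$. We identify $H$ with the harmonic forms, and we use the K\"ahler identities freely \cite[Chapter 6]{Vo}. Put
\[V_\omega=\{x:\omega(x)\text{ is harmonic}\},\qquad W_\omega=\{a(\eta):\eta\perp H\}.\]
By the $dd^c$-lemma, $\CH(X)=V_\omega\oplus W_\omega$. The summands are stable under $\ell$ and orthogonal for $\hat Q(x,x')=\dg(xx')$. The \emph{Arakelov Chow group} $V_\omega$ is an extension of $H$ in the sense of Section 2, and $\epsilon$ is multiplication by $a(1)$. The other summand is dealt with by a result of K\"unnemann \cite{Ku}, whose proof we include.

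\begin{lemma}\label{lem:W}
Properties \textup{(HL)} and \textup{(HI)} hold on $W_\omega$. They also hold on the subspace of those $x\in W_\omega$ for which $\omega(x)$ is invariant under a given group of holomorphic isometries.
\end{lemma}
\begin{proof}
The map $x\mapsto\omega(x)$ identifies $W_\omega^p$ with $dd^cA^{p-1}$. Consider the space of complex forms $\mathcal C=\im\partial\db^*$. The operator $\db$ maps $\mathcal C$ bijectively onto $\im\partial\db$ and commutes with $\omega\wedge$. By the K\"ahler identities, $\partial\db^*$ commutes with $\omega\wedge$ and its adjoint, so $\mathcal C$ is an $\mathfrak{sl}_2$-submodule of the forms. Hence $\omega^{n+1-2p}$ maps $\mathcal C^{p,p-1}$ bijectively onto $\mathcal C^{n+1-p,n-p}$. Applying $\db$, and passing to forms fixed by the relevant symmetries, gives (HL).

Write $0\ne x\in W^p_\omega$ as $a(\eta)$ with $\eta\in\im\partial^*\db^*$ real. Then $\gamma=\partial\eta$ is a nonzero element of $\mathcal C^{p,p-1}$. If $\ell^{n+2-2p}x=0$, then $\omega^{n+2-2p}\gamma=0$, so $\gamma$ is pointwise primitive. Stokes' theorem and the pointwise Hodge--Riemann relations give
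\[(-1)^p\,\dg(x^2\ell^{n+1-2p})=\frac1{4\pi}\int_X(-1)^{p-1}i\,\gamma\wedge\bar\gamma\wedge\omega^{n+1-2p}>0.\qedhere\]
\end{proof}

Define $\mu(X,\ell)$ to be the margin of $V_\omega$. By Proposition \ref{prop:margin} and Lemma \ref{lem:W}, this agrees with the definition in the introduction. In particular,
\begin{equation}\label{eq:crit}
\mu(X,\ell)>0\ \Longrightarrow\ \ell\text{ is a Lefschetz class}.
\end{equation}
For $t>0$ and $c\in\R$ we have
\begin{equation}\label{eq:scale}
\mu(X,t\ell+a(c))=t\mu(X,\ell)+c.
\end{equation}

\begin{lemma}\label{lem:theta}
Let $\sigma\colon H\to\CH(X)$ be any graded section of $\zeta$, and write $\ell\sigma z-\sigma Lz=a(\theta(z))$. For the section of $V_\omega$ obtained by projecting $\sigma$, the form $\kappa z$ is the harmonic part of $\theta(z)$. Consequently $\mu$ is continuous along segments of positive classes.
\end{lemma}
\begin{proof}
The projection onto $V_\omega$ commutes with $\ell$, and it sends $a(\theta)$ to $a$ of the harmonic part of $\theta$. Along a segment we may keep $\sigma$ fixed. Then $\theta(z)$ is affine in the parameter, and harmonic projection is continuous in it.
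\end{proof}

\begin{lemma}\label{lem:mono}
If $f\ge0$ and both $\ell$ and $\ell+a(f)$ are positive, then $\mu(X,\ell+a(f))\ge\mu(X,\ell)$.
\end{lemma}
\begin{proof}
Put $\ell_s=\ell+a(sf)$ and $\omega_s=\omega(\ell_s)$. The Lefschetz module $H$ does not depend on $s$. Fix $z\in P^p$, put $m=n-2p$, and choose lifts $x_s=x_0+a(\eta_s)\in V_{\omega_s}$ with $\eta_s$ smooth in $s$. The harmonic form $\alpha_s=\omega(x_s)$ is pointwise primitive. The derivative of $h(z,z)=(-1)^p\dg(x_s^2\ell_s^{m+1})$ is
\[(-1)^p\frac{m+1}2\int_Xf\,\alpha_s^2\,\omega_s^m+(-1)^p\int_X\dot\eta_s\,\alpha_s\,\omega_s^{m+1}.\]
The first term is nonnegative and the second vanishes.
\end{proof}

\subsection{Fiber bundles}
\begin{proof}[Proof of Theorem \ref{thm:fib}]
Let $r=\dim F$. Choose classes $f_\nu\in H^{j_\nu}(Y)$ restricting to a basis of $H(F)$, and lifts $\hat f_\nu\in\CH^{j_\nu}(Y)$. By the Leray--Hirsch theorem the $f_\nu$ form a basis of $H(Y)$ over $H(X)$. We omit $\pi^*$ from the notation. Write
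\[\zeta(M)f_\nu=\sum_{\nu'}c_{\nu\nu'}f_{\nu'},\qquad c_{\nu\nu'}\in H^{j_\nu+1-j_{\nu'}}(X).\]
For $0<t\le1$ put $\ell_t=\ell+tM$, and identify $H(X)\otimes H(F)$ with $H(Y)$ by
\[z\otimes f_\nu|_F\longmapsto e_t(z,\nu)=t^{j_\nu-r/2}zf_\nu.\]
We show that in these coordinates the triple $(Q_t,L_t,\kappa_t)$ of $(Y,\ell_t)$ converges to that of a tensor product.

The integral $\int_Yzz'f_\nu f_{\nu'}$ vanishes if $j_\nu+j_{\nu'}<r$. It equals $\int_Xzz'\int_Ff_\nu f_{\nu'}$ if $j_\nu+j_{\nu'}=r$. Hence $Q_t$ tends to the product form. Also
\[L_te_t(z,\nu)=e_t(Lz,\nu)+\sum_{\nu'}t^{\deg c_{\nu\nu'}}e_t(zc_{\nu\nu'},\nu'),\]
so $L_t$ tends to $L\otimes1+1\otimes\zeta(M)|_F$.

It remains to treat $\kappa_t$. The K\"ahler form $\omega_t=\omega(\ell_t)$ dominates both $\pi^*\omega(\ell)$ and $t\omega(M)$, and its volume is $O(t^r)$. So if $\beta$ is a fixed form on $X$, and $\beta'$ is a fixed form on $Y$ of degree at most $2j$, then
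\begin{equation}\label{eq:L2}
\|\beta\wedge\beta'\|_{L^2(\omega_t)}=O(t^{r/2-j}).
\end{equation}
In particular $e_t(z,\nu)$ has a representative of bounded norm. Its harmonic representative therefore has bounded norm too.

Let $\sigma_X$ be a section of the Arakelov Chow group of $(X,\ell)$, with operator $\kappa$. Define a section on $Y$ by $\sigma(zf_\nu)=\sigma_X(z)\hat f_\nu$. By \eqref{eq:exact} there are forms $\eta_\nu$ on $Y$ and $\eta_{z,c}$ on $X$ with
\[M\hat f_\nu=\sum_{\nu'}\sigma_X(c_{\nu\nu'})\hat f_{\nu'}+a(\eta_\nu),\qquad\sigma_X(z)\sigma_X(c)=\sigma_X(zc)+a(\eta_{z,c}).\]
Here $\eta_\nu$ has degree $2j_\nu$, and $\eta_{z,c}=0$ when $c$ has degree zero. Thus $\ell_t\sigma(zf_\nu)-\sigma(L_tzf_\nu)$ is the image under $a$ of
\[\kappa z\wedge\omega(\hat f_\nu)+t\Big(\omega(\sigma_Xz)\wedge\eta_\nu+\sum_{j_{\nu'}\le j_\nu}\eta_{z,c_{\nu\nu'}}\wedge\omega(\hat f_{\nu'})\Big).\]
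Multiply by $t^{j_\nu-r/2}$. The first term becomes a closed form representing $e_t(\kappa z,\nu)$. The rest has $L^2$ norm $O(t)$, by \eqref{eq:L2}. Lemma \ref{lem:theta} and the Cauchy--Schwarz inequality now give
\[Q_t\big(\kappa_te_t(z,\nu)-e_t(\kappa z,\nu),\,e_t(z',\nu')\big)=O(t).\]
Since the limit of $Q_t$ is nondegenerate, $\kappa_t\to\kappa\otimes1$. The theorem follows from the continuity of the margin and Corollary \ref{cor:tensor}.
\end{proof}

\section{Lefschetz Properties}
Write $\ell_\lambda$ for the first Chern class of $L_\lambda$ with its standard metric. It is positive on $X_\lambda$. After pulling back to a common flag variety, it is additive in $\lambda$.

\subsection{Cominuscule varieties}
Let $\varpi$ be a cominuscule fundamental weight, and put $X=G/P=X_\varpi$. We use the following standard facts \cite[Part II, Chapters 13--14]{Ja}. Minimal coset representatives $w$ have lifts $\dot w\in G(\Z)\cap K$. The Bruhat cell $C_w=B\dot wP/P$ is an affine space over $\Z$ whose dimension is the length $|w|$. Let $X_w$ be its closure. The extremal weight section $p_w$ generates $L_\varpi$ on $C_w$, and its divisor on $X_w$ is a combination of the $X_v$ with $|v|=|w|-1$. If $v_\varpi$ is a unit highest weight vector, then
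\[\|p_w\|(uP)=|\langle uv_\varpi,\dot wv_\varpi\rangle|\qquad(u\in K).\]
So $g_w=-\log\|p_w\|^2$ is nonnegative, and it vanishes only at the point $\dot wP$.

The manifold $X(\C)$ is a Hermitian symmetric space, so its harmonic forms are its $K$-invariant forms. The next lemma is due to Kostant \cite{Ko1,Ko2}.

\begin{lemma}\label{lem:kostant}
Each $H^k$ has an $L^2$-orthogonal basis of harmonic forms $s_w$, indexed by the $w$ with $|w|=k$, with the following property. The restriction of $s_w$ to $C_w$ is a positive volume form, and its restriction to every other cell of dimension $k$ is identically zero.
\end{lemma}
\begin{proof}
The unipotent radical of $P$ is abelian and acts trivially on the tangent space $T$ at the base point. By \cite[Theorem 5.14 and \S8]{Ko1}, $\Lambda^kT$ is a direct sum of pairwise nonisomorphic irreducible $P$-modules $I_w$, $|w|=k$. Moreover $I_w$ contains the top exterior power of the tangent space of $\dot w^{-1}C_w$. The $I_w$ are mutually orthogonal; let $\Pi_w$ be the projection onto $I_w$.

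Real $(k,k)$-forms on $T$ correspond to hermitian forms on $\Lambda^kT$. Let $s_w$ be the invariant form corresponding to $\xi\mapsto|\Pi_w\xi|^2$. These forms are pointwise orthogonal, since $\tr\Pi_w\Pi_v=0$ for $v\ne w$, and there are $\dim H^k$ of them.

Let $x=b\dot vP\in C_v$ with $b\in B$, and choose $u\in K$ with $uP=x$. The element $(b\dot v)^{-1}$ carries $\Lambda^kT_xC_v$ into $I_v$. So does $u^{-1}$, because $u^{-1}b\dot v\in P$. This gives the statement about restrictions.
\end{proof}

Heights on flag varieties have been computed by Schubert calculus and by localization; see \cite{Ma,KK}. What matters here is the choice of section. If it is normalized against the Schubert schemes, no height needs to be computed.

\begin{proposition}\label{prop:comin}
If $\varpi$ is cominuscule, then $\mu(X_\varpi,\ell_\varpi)>0$.
\end{proposition}
\begin{proof}
The $X_w$ with $|w|=k-1$ give a basis of the dual of $H^{k-1}$. So each $z\in H^k$ has a unique lift $\sigma z\in V_\omega^k$ with
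\[\dg(\sigma z|X_w)=0\qquad\text{for all }|w|=k-1.\]
Now let $|w|=k$, and apply $\dg(\,\cdot\,|X_w)$ to $\ell_\varpi\sigma z=\sigma Lz+a(\kappa z)$. Formula \eqref{eq:ind}, with the section $p_w$, gives
\[\int_{X_w}g_w\,z=\int_{X_w}\kappa z,\]
where $z$ denotes the harmonic form. By Lemma \ref{lem:kostant} it follows that
\begin{equation}\label{eq:diag}
\kappa s_w=\kappa_ws_w,\qquad\kappa_w=\int_{C_w}g_ws_w\Big/\int_{C_w}s_w.
\end{equation}
Thus $\kappa$ is positive semidefinite for the $L^2$ inner product, and positive definite on $H^k$ for every $k\ge1$.

Let $0\ne z\in P^p$ and $m=n-2p$. Weil's formula for the Hodge star operator \cite[Proposition 6.29]{Vo} reads
\[*L^jz=(-1)^p\frac{j!}{(m-j)!}L^{m-j}z.\]
Substituting it in \eqref{eq:h}, we obtain
\[h(z,z)=\frac12\sum_{j=0}^m\frac{(m-j)!}{j!}\,(\kappa L^jz,L^jz)_{L^2}.\]
Every term is nonnegative. The last is positive, since $L^mz$ is nonzero of degree $n-p\ge1$.
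\end{proof}

\subsection{Concavity on flag varieties}
\begin{proposition}\label{prop:super}
Let $X$ be any flag variety of $G$. If $\ell_0$ and $\ell_1$ are positive classes with $K$-invariant curvature forms, then
\[\mu(X,\ell_0+\ell_1)\ge\mu(X,\ell_0)+\mu(X,\ell_1).\]
\end{proposition}
\begin{proof}
Put $\ell_s=(1-s)\ell_0+s\ell_1$. By \eqref{eq:scale} it is enough to show that if $\ell_0$ and $\ell_1$ have positive margin, then so does $\ell_s$ for $0\le s\le1$.

Let $V\subset\CH(X)$ be the subring of those $x$ for which $\omega(x)$ is $K$-invariant. It is finite-dimensional, because $K$ acts transitively and the kernel of $x\mapsto\omega(x)$ is $a(H)$. If $\omega$ is an invariant K\"ahler form, its harmonic forms are invariant, so
\[V=V_\omega\oplus(V\cap W_\omega).\]
Let $\ell\in V^1$ be positive. By Proposition \ref{prop:margin} and Lemma \ref{lem:W}, $(V,\hat Q,\ell)$ is a Lefschetz module if $\mu(X,\ell)>0$. If $\mu(X,\ell)=0$, the function $\Delta$ of Lemma \ref{lem:concave} vanishes at $\ell$.

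By Lemma \ref{lem:theta}, the margin of $\ell_s$ attains a minimum $-c_0$ at some $s_0\in[0,1]$. Suppose that $c_0\ge0$. For $c>c_0$, all the classes $\ell_s+a(c)$ have positive margin, so Lemma \ref{lem:concave} gives
\[\Delta(\ell_{s_0}+a(c))\ge\min\{\Delta(\ell_0+a(c)),\,\Delta(\ell_1+a(c))\}.\]
As $c\to c_0$ the left side tends to zero. The right side has a positive limit, since $\ell_0+a(c_0)$ and $\ell_1+a(c_0)$ have positive margin. This is a contradiction.
\end{proof}

\subsection{Toric varieties}
Here we deduce hard Lefschetz from the Hodge index inequality on divisors, in the manner of McMullen \cite{McM} and de Cataldo--Migliorini \cite{dCM}.

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Arithmetic ampleness implies that $\dg(\bar L|_q)>0$ at every torus-fixed $\Z$-point $q$. We show by induction on $n$ that this condition, for an invariant metric of positive curvature, forces $\ell=\hat c_1(\bar L)$ to have positive margin. The theorem then follows from \eqref{eq:crit}. For $n=0$ the margin is $2\,\dg(\ell)$.

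Let $n\ge1$, and suppose that $\mu(X,\ell)\le0$. Adding a constant $a(c)$ with $c\ge0$ preserves the hypotheses, so we may assume that $\mu(X,\ell)=0$. Proposition \ref{prop:margin} gives $x\in V_\omega^p$ with $2p\le n$, $\ell^{n+1-2p}x=0$ and $\alpha=\omega(x)\ne0$. The form $\alpha$ is pointwise primitive.

Choose a fixed point $q$, and let $s$ be the torus eigensection generating $L$ on the affine chart $\mathbb A^n$ centered at $q$. Its divisor is $\sum b_iD_i$, with $b_i\ge0$ and the $D_i$ smooth toric divisors. On $\C^n$ the function $g=-\log\|s\|^2$ is plurisubharmonic and invariant under the scalar circle action. The mean value inequality gives $g\ge g(0)=2\,\dg(\bar L|_q)>0$. By \eqref{eq:ind},
\[0=(-1)^p\sum b_i\,\dg(x^2\ell^{n-2p}|D_i)+\frac{(-1)^p}2\int_Xg\,\alpha^2\,\omega^{n-2p}.\]
By induction $\ell|_{D_i}$ is a Lefschetz class, and (HI) on $D_i$ applies to $x|_{D_i}$. So the first term is nonnegative. The second is positive, a contradiction.
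\end{proof}

\section{Proof of Theorem \ref{thm:main}}
The results above reduce any flag variety to those of Picard rank one.

\begin{proposition}\label{prop:reduce}
Let $\lambda=\sum_{i\in I}n_i\varpi_i$, where the $\varpi_i$ are distinct fundamental weights of $G$ and all $n_i>0$. Then
\[\mu(X_\lambda,\ell_\lambda)\ge\sum_{i\in I}n_i\,\mu(X_{\varpi_i},\ell_{\varpi_i}).\]
\end{proposition}
\begin{proof}
The projection $\pi_i\colon X_\lambda\to X_{\varpi_i}$ is smooth. Its fiber is a Schubert variety, so restriction to the fiber is onto in cohomology. For $t>0$ we have
\[(1+|I|t)\,\ell_\lambda=\sum_{i\in I}(n_i\pi_i^*\ell_{\varpi_i}+t\ell_\lambda),\]
and each summand is positive with invariant curvature. Proposition \ref{prop:super} and \eqref{eq:scale} give
\[(1+|I|t)\,\mu(X_\lambda,\ell_\lambda)\ge\sum_{i\in I}\mu(X_\lambda,n_i\pi_i^*\ell_{\varpi_i}+t\ell_\lambda).\]
Let $t\to0$ and apply Theorem \ref{thm:fib} to each term on the right.
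\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:comin} and \ref{prop:reduce} show that $\mu(X_\lambda,\ell_\lambda)>0$. A metric that is pointwise at most the standard one has class $\ell_\lambda+a(f)$ with $f\ge0$. If its curvature is positive, then its margin is positive by Lemma \ref{lem:mono}. By \eqref{eq:crit} it is a Lefschetz class.
\end{proof}

\section{Concluding Remarks}
For $X=\PP^n$, formula \eqref{eq:diag} gives $\kappa=1+\frac12+\dots+\frac1k$ on $H^k$. Then \eqref{eq:h} with $z=1$ recovers the known height $\frac12\sum_{k=1}^n\sum_{j=1}^k\frac1j$ of projective space \cite{BGS}.

We have not proved the conjectures for every flag variety. By Proposition \ref{prop:reduce}, it would suffice to show that $\mu(X_\varpi,\ell_\varpi)>0$ for the fundamental weights that are not cominuscule. The proof of Lemma \ref{lem:kostant} does not extend to them, because the unipotent radical acts nontrivially on the tangent space.

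Nor have we treated arbitrary arithmetically ample metrics, even on Grassmannians. For such a metric the small sections may vanish on hypersurfaces that are not cellular, and formula \eqref{eq:ind} then involves heights of homologically trivial cycles, whose signs we do not control.

\end{document}
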